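\documentclass[11pt,reqno]{amsart}

\usepackage[margin=27mm]{geometry}
\usepackage{mathtools,amssymb,enumitem}
\usepackage[colorlinks,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*),leftmargin=*,itemsep=2pt}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bE}{\bar E}
\newcommand{\bG}{\bar\Gamma}
\newcommand{\bu}{\bar u}
\newcommand{\bV}{\bar V}
\newcommand{\bc}{\bar\chi}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}

\title[Mullins--Sekerka flow through topological changes]{Convergence of a Parametric Boundary Integral Method for the Mullins--Sekerka Flow through Topological Changes}
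\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a fully discrete parametric scheme for the two-phase Mullins--Sekerka flow, in the flat torus of dimension two or three, converges for all time and through arbitrary changes of topology. One step solves a linear system on a polygon or a triangulated surface, moves the vertices, and keeps the region of positive winding number. For every initial set of finite perimeter, a subsequence of the discrete solutions converges to a global varifold solution with the sharp energy inequality. The whole family converges with an algebraic rate while a smooth solution exists, and it still converges if that solution continues smoothly after components have vanished. The mesh need not be shape regular or quasi-uniform, and the mesh size and the time step may tend to zero independently. The limit is identified by a stability estimate for approximate varifold solutions, which also gives weak--strong uniqueness in every dimension without any rectifiability assumption.
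\end{abstract}

\subjclass[2020]{65M12 (primary); 65M38, 35R37, 49Q20, 53E10 (secondary).}
\keywords{Mullins--Sekerka flow, parametric finite element method, topological change, varifold solution, relative entropy, weak--strong uniqueness}

\maketitle

\section{Introduction}\label{sec:intro}

The Mullins--Sekerka flow \cite{MS63} is the gradient flow of the perimeter for the $H^{-1}$ metric and the basic sharp-interface model of coarsening. Much of its interest lies in the events at which it ceases to be smooth: particles vanish, necks break and neighbors merge. The parametric methods of Barrett, Garcke and N\"urnberg (BGN) \cite{BGN08,BGN10} represent the interface by a polygon or a triangulated surface, solve one linear system per step, and decrease the perimeter whatever the size of the step. A volume-conserving variant is given in \cite{Nur23}.

Convergence proofs for methods of this type are recent. For mean curvature flow, they cover curves \cite{BL25,Rao26,Li26a} and surfaces with elements of high degree \cite{Li26b}. For the Mullins--Sekerka flow, Eto \cite{Eto26} proved first-order convergence of a boundary element scheme to a smooth closed curve in the plane, under the condition $h\le c\tau^2$ on the mesh size and the time step. All these proofs compare the discrete interface with a parametrization of a smooth one, and so they end at the first singularity. Other computational approaches to the flow include point-cloud varifolds \cite{EI26} and interface surgery \cite{Ram26}. To our knowledge, no fully discrete sharp-interface scheme for this flow has been shown to converge beyond a singularity, or in three dimensions. This paper gives a linear scheme that does both.

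We work in the flat torus $\T=\R^d/\Z^d$. A family of sets $E(t)\subset\T$, with outer normal $\nu$, mean curvature $\kappa$ and normal velocity $V$, solves the flow if
\begin{equation}\label{eq:MS}
\begin{cases}
\Delta u=0&\text{in }\T\setminus\partial E(t),\\
u=\kappa,\quad V=\partial_\nu u_{\rm ext}-\partial_\nu u_{\rm int}&\text{on }\partial E(t).
\end{cases}
\end{equation}
The scheme, defined in Section~\ref{sec:scheme}, produces polyhedral sets $E^m$ and potentials $u^m$ at the times $t_m=m\tau$. Besides $h$ and $\tau$, it has a damping parameter $\beta$, a frequency cutoff $L$ for the Green function, and a tolerance $\eta\ge0$ for optional remeshing. Its consistency error is
\begin{equation}\label{eq:epsstar}
\eps_*=\beta^{1/2}+(\tau/\beta)^{1/d}+\beta^{-1/2}\big(h+L^{-1/2}\big)+h^2L^{5/2}+\eta .
\end{equation}
With $\delta=\max(h,\tau)$, the choice $\beta=\delta^{1/3}$, $L=\delta^{-2/3}$, $\eta\le\delta^{1/6}$ gives $\eps_*\le C\delta^{1/6}$, so no relation between $h$ and $\tau$ is needed. We put $E_h(t)=E^m$ and $u_h(t)=u^m$ for $t_m\le t<t_{m+1}$. The perimeter is denoted by $P$, and the norm of $L^2(\T)$ by $\|\cdot\|$.

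Our main result is the following.

\begin{theorem}\label{thm:main}
Let $d\in\{2,3\}$, and let $E_0\subset\T$ be any set of finite perimeter with $0<|E_0|<1$. Run the scheme under hypothesis \textup{(S)} of Section~\ref{sec:hyp} from a polyhedral set $E^0$, and let $\eps_0=|E^0\triangle E_0|+|P(E^0)-P(E_0)|$.
\begin{enumerate}
\item Every step is well defined, and $P(E^{m+1})+\tau\|\nabla u^m\|^2\le P(E^m)$ for all $m$.
\item Every sequence of discretizations with $\eps_*+\eps_0\to0$ has a subsequence that converges to a weak solution $(E,\mu,u,u)$ on $[0,\infty)$ in the sense of Definition~\ref{def:weak}, with $E(0)=E_0$ and initial energy $P(E_0)$. For every $T>0$,
\[
\sup_{t\le T}|E_h(t)\triangle E(t)|\to0,\qquad u_h\rightharpoonup u\quad\text{in }L^2(0,T;H^1(\T)),
\]
and the boundary varifolds of $E_h(t)$ converge to $\mu_t$ weakly as measures in space and time. Moreover, $\mu_t(\T)+\int_{t'}^t\|\nabla u\|^2\le\mu_{t'}(\T)$ for almost all $t'<t$.
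\item Let $\bE$ be a smooth solution on $[0,T]$, as in \textup{(E)}, with $\bE(0)=E_0$. There are $c,C>0$, depending on $\bE$ and $T$, such that, for $\eps_*+\eps_0\le c$ and $t_m\le T$,
\[
|E^m\triangle\bE(t_m)|^2+|P(E^m)-P(\bE(t_m))|^2+\int_{\partial E^m}\dist(\cdot,\partial\bE(t_m))^2\dd S\le C\big(\eps_0+\eps_*^{1/(11d)}\big).
\]
\item Let $\bE$ be a piecewise smooth solution on $[0,T]$, as in \textup{(E$'$)}, with $\bE(0)=E_0$. Then $\sup_{t\le T}|E_h(t)\triangle\bE(t)|\to0$ as $\eps_*+\eps_0\to0$, without passing to a subsequence.
\end{enumerate}
\end{theorem}

The proof is given in Section~\ref{sec:proof}. Part (b) makes no assumption on the singularities or on the convergence of the perimeters. Part (d) applies to Ostwald ripening, in which particles disappear while the others remain smooth.

The theorem has the following limits. The damping is essential to the proof, so the undamped scheme of \cite{Eto26} is not covered, and the exponent in (c) is far below the first order obtained there for smooth curves. After a general singularity, we claim neither uniqueness nor integer multiplicity of the limit. We give no bound on the number of simplices.

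Global weak solutions of \eqref{eq:MS} have been constructed by minimizing movements \cite{LS95,Rog05,HS24}, where each step is a global minimization over all sets, and as limits of the Cahn--Hilliard equation \cite{Chen96}. Discretizations of that equation converge to \eqref{eq:MS} when a smooth solution exists \cite{FP05}. Fischer, Hensel, Laux and Simon \cite{FHLS} proved weak--strong uniqueness in bounded domains of dimension two and three, for the integer rectifiable varifold solutions of \cite{HS24}. Their result applies neither to discrete solutions nor to limits of unknown multiplicity. We therefore prove the following theorem, which holds in every dimension and allows residuals of size $\eps$ in the equations.

\begin{theorem}\label{thm:stab}
Let $d\ge2$, and let $\bE$ be a smooth solution on $[0,T]$ with potential $\bu$. There are $c,C>0$ with the following property. If $(E,\mu,u,v)$ is an $\eps$-solution with initial energy $e_0$, in the sense of Definition~\ref{def:weak}, and
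\[
\mathfrak d:=|E(0)\triangle\bE(0)|+|e_0-P(\bE(0))|+\eps^{1/(11d)}\le c,
\]
then
\[
\sup_{t\le T}\Big(|E\triangle\bE|^2+|P(E)-P(\bE)|^2+\int\dist(\cdot,\partial\bE)^2\dd\mu_t\Big)+\Big(\int_0^T\|\nabla(u-\bu)\|^2\dd t\Big)^2\le C\mathfrak d .
\]
In particular, a weak solution with the initial set and the initial energy of $\bE$ coincides with $\bE$.
\end{theorem}

\subsection*{Strategy and organization}
We never compare parametrizations. The proof has three steps.

(I) We measure the distance from a smooth solution by the relative entropy of \cite{FH20,FLS20,FHLS}. Its evolution contains one term that is not visibly quadratic, the pairing of a flux error $W$ with an explicit vector field $G$ (Lemma~\ref{lem:entropy}).

(II) We bound this term from above (Lemmas~\ref{lem:test} and~\ref{lem:flux}), which gives Theorem~\ref{thm:stab}.

(III) We show that the iterates form a $C\eps_*$-solution (Section~\ref{sec:fd}). Compactness and Theorem~\ref{thm:stab} then give Theorem~\ref{thm:main}.

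The argument departs from earlier work at three points.

First, in \cite{FHLS} the nonlocal terms are estimated after the weak interface has been shown to be a $C^1$ graph at times of moderate dissipation. No such regularity is available here. We show instead that $G$ is close in $L^2$ to the gradient of a function $\psi$ that is nonpositive in $E(t)$ and nonnegative outside, up to a small set. Then $E(t)$ nearly minimizes $E\mapsto\int_E\psi$ among all sets, and the continuity equation turns this into the required one-sided bound. The construction of $\psi$ starts from a Lipschitz approximation by maximal functions, as in \cite{DS14}.

Second, small pieces of the wrong phase cannot be excluded. We use a monotonicity formula with a Sobolev potential, an idea of Sch\"atzle \cite{Sch01}, to show that they lie essentially where a Bessel potential of the flux error is large. We cut this set out of $\psi$, at a cost that the dissipation absorbs in every dimension.

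Third, winding numbers are a known device for topological changes in front tracking \cite{Pol26,QLHMR26}. We show that the volume discarded by our rule is at most a small multiple of the perimeter that it saves (Lemma~\ref{lem:clip}). The total error of all topological changes is therefore small, however many there are.

Appendix~\ref{app:tools} lists the classical results that we use, and Appendix~\ref{app:new} proves the lemmas whose proofs are not in the main text.

\section{Problem setting}\label{sec:setting}

\subsection{The Mullins--Sekerka flow}\label{sec:flow}
Integrals without a domain are taken over $\T$, and $\langle\phi\rangle=\int\phi$. A set $E$ of finite perimeter has the indicator $\chi$, the reduced boundary $\partial^*E$ and the outer normal $n$, and $\mathrm dS$ is the surface measure. An oriented varifold is a finite nonnegative measure $\mu$ on $\T\times\mathbb S^{d-1}$, with variables $(x,p)$. We write $\mu(S)$ for $\mu(S\times\mathbb S^{d-1})$ and $\dv_pY=\dv Y-p\cdot(p\cdot\nabla)Y$. The boundary varifold of $E$ is $\mathrm dS|_{\partial^*E}\otimes\delta_n$.

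\begin{definition}\label{def:weak}
Let $\eps\ge0$. An \emph{$\eps$-solution} on $[0,T]$ with initial energy $e_0$ consists of measurable families of sets $E(t)$ and oriented varifolds $\mu_t$, and of potentials $u,v\in L^2(0,T;H^1(\T))$, with the following properties.
\begin{enumerate}[label=(W\arabic*)]
\item\label{W1} For all $t$ and all $Y\in C^1(\T;\R^d)$, we have $\int p\cdot Y\dd\mu_t=\int\chi(t)\dv Y$.
\item\label{W2} For all $t$ and all $\psi\in C^2(\T)$,
\[
\Big|\int(\chi(t)-\chi(0))\psi+\int_0^t\!\!\int\nabla u\cdot\nabla\psi\Big|\le\eps\|\psi\|_{C^2}.
\]
\item\label{W3} There is $\eps_1\ge0$ with $\|\eps_1\|_{L^2(0,T)}\le\eps$ such that, for almost all $t$ and all $Y\in C^2(\T;\R^d)$,
\[
\Big|\int\dv_pY\dd\mu_t-\int\chi\dv(vY)\Big|\le\eps_1(t)\|Y\|_{C^2}.
\]
\item\label{W4} For all $t$, we have $\mu_t(\T)\le e(t):=e_0-\frac12\int_0^t(\|\nabla u\|^2+\|\nabla v\|^2)$.
\end{enumerate}
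A \emph{weak solution} is a $0$-solution.
\end{definition}

For $\eps=0$, these are the equations and the energy inequality of \cite[Definition~1]{FHLS}, written on the torus. We do not require $\mu_t$ to be rectifiable or the potentials to be harmonic in the phases. The scheme has $v=u$, and the second potential is allowed in order to include the solutions of De Giorgi type.

By \ref{W1} and \ref{W4}, we have $P(E(t))\le e(t)\le e_0$. Let $\phi=\chi(t)-\chi(t')$, and let $\phi_\ell$ be its mollification at the scale $\ell<\frac14$. We write $\|\phi\|_{L^1}=\int\phi(\phi-\phi_\ell)+\int\phi\phi_\ell$ and use \ref{W2} and \ref{A:moll}. This gives
\begin{equation}\label{eq:modulus}
\|\chi(t)-\chi(t')\|_{L^1}\le C\big(\ell+|t-t'|^{1/2}\ell^{-1/2}+\eps\ell^{-2}\big),
\end{equation}
where $C$ depends only on $d$ and on a bound for $e_0$.

\subsection{The scheme}\label{sec:scheme}
A polyhedral set is a finite union of $d$-simplices, up to a null set. Its boundary $\Gamma$ is the union of the faces that separate it from its complement, and need not be a manifold. A \emph{mesh of size $h$} is a triangulation of $\Gamma$, as a simplicial complex, in which every simplex has circumradius at most $h$. Such a mesh always exists, because uniform refinement of any triangulation halves all circumradii. Arbitrarily short edges and small angles are allowed.

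Let $X_j$ be the vertices, $\varphi_j$ the hat functions and $\omega_j=\int_\Gamma\varphi_jn\dd S$ the vertex normals. Let $S_h$ be the space of continuous piecewise affine vector fields on $\Gamma$, let $I_h$ be the nodal interpolation, and let $\mathcal P_L$ be the space of real trigonometric polynomials with frequencies $|k|\le L$. One step from $E^m$, with boundary $\Gamma=\Gamma^m$, has three parts.

\emph{Solve.} Choose a mesh of size $h$. Find $(V,u)=(V^m,u^m)\in S_h\times\mathcal P_L$ such that, for all $(\varphi,\psi)\in S_h\times\mathcal P_L$,
\begin{align}
\int\nabla u\cdot\nabla\psi&=-\sum_j\psi(X_j)\,\omega_j\cdot V(X_j),\label{eq:step1}\\
\int_\Gamma\nabla_\Gamma(\mathrm{id}+\tau V):\nabla_\Gamma\varphi\dd S+\beta(V,\varphi)_{H^1(\Gamma)}&=\sum_ju(X_j)\,\omega_j\cdot\varphi(X_j).\label{eq:step2}
\end{align}
Equation \eqref{eq:step1} is equivalent to $\sum_j\omega_j\cdot V(X_j)=0$ together with
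\begin{equation}\label{eq:green}
u=\langle u\rangle-\sum_j\mathcal G_L(\cdot-X_j)\,\omega_j\cdot V(X_j),\qquad\mathcal G_L(x)=\sum_{0<|k|\le L}\frac{\mathrm e^{2\pi\mathrm ik\cdot x}}{4\pi^2|k|^2}.
\end{equation}
Hence the unknowns are the vertex velocities and one multiplier, and all matrix entries are finite sums. If every $\omega_j$ vanishes, we set $\langle u\rangle=0$. For $\beta=0$ and $d=2$, this is the variational form of the step in \cite{Eto26}, up to the normalization of time, with the matrix $\mathcal G_L(X_i-X_j)$ in place of the pseudo-inverse of the Galerkin matrix. The gradient part of the damping is the deformation rate of \cite{HL22}.

\emph{Move.} Let $U=\tau V$, and move $\Gamma$ by $x\mapsto x+U(x)$. The moved surface may intersect itself. It is the oriented boundary of an integer-valued function $w$, its winding number, which changes by one across each sheet (see \ref{A:homotopy}). On the torus, $w$ is determined up to an integer, which we fix by $\int w-|E^m|\in(-\frac12,\frac12]$. We set
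\[
\tilde E^{m+1}=\{w\ge1\}.
\]
This polyhedral set may have a different topology from $E^m$.

\emph{Remesh.} Let $E^{m+1}$ be any polyhedral set with
\begin{equation}\label{eq:remesh}
P(E^{m+1})\le P(\tilde E^{m+1}),\qquad|E^{m+1}\triangle\tilde E^{m+1}|\le\eta\big(\tau+P(\tilde E^{m+1})-P(E^{m+1})\big).
\end{equation}
The choice $E^{m+1}=\tilde E^{m+1}$ is always admissible. The condition leaves room for coarsening and for deleting tiny components.

\subsection{Hypotheses}\label{sec:hyp}
The first hypothesis concerns the scheme. The other two concern the solution, and they enter Theorem~\ref{thm:main} only in (c) and (d).
\begin{enumerate}
\item[(S)] The parameters satisfy $0<h\le\frac18$, $0<\tau\le\beta\le1$, $L\ge1$ and $\eta\ge0$.
\item[(E)] A \emph{smooth solution} on $[0,T]$ is a family of open sets $\bE(t)$ whose boundaries $\bG(t)$ are nonempty closed embedded hypersurfaces, smooth in space and time, and which solves \eqref{eq:MS}. Its potential $\bu$ is then Lipschitz, and smooth up to $\bG$ from each side, in space and time.
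\item[(E$'$)] A \emph{piecewise smooth solution} is a family $\bE(t)$, $0\le t\le T$, that is continuous in $L^1$, has continuous perimeter, and is a smooth solution on the compact subintervals of each $[T_{i-1},T_i)$, for some $0=T_0<\dots<T_k=T$.
\end{enumerate}
A smooth solution with normal velocity $\bV$ satisfies, for $\phi\in H^1(\T)$,
\begin{equation}\label{eq:smooth}
\frac{\mathrm d}{\mathrm dt}\int\bc\,\phi=\int_{\bG}\bV\phi\dd S=-\int\nabla\bu\cdot\nabla\phi,\qquad\frac{\mathrm d}{\mathrm dt}P(\bE)=-\|\nabla\bu\|^2 .
\end{equation}

\section{The stability of smooth solutions}\label{sec:stab}

In this section, $d\ge2$ is arbitrary. We fix a smooth solution and an $\eps$-solution with $e_0\le P(\bE(0))+1$. The constants $C$, $c$ and the small threshold $\delta_0\le1$ depend only on $d$, $T$ and the smooth solution.

Let $s$ be the signed distance to $\bG(t)$, negative in $\bE(t)$. Choose $r_0\le\frac18$ such that $s$ is smooth on $\{|s|\le4r_0\}$. There, we put $\nu=\nabla s$, and we use the coordinates $(y,s)$, where $y=\pi(x)\in\bG$ is the nearest point. Functions on $\bG$ are extended constantly in $s$. Then $\partial_ts=-\bV$. We define
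\[
\xi=\zeta(s)\nu,\qquad\vartheta=\theta(s),\qquad B=\zeta_1(s)\bV\nu
\]
with the following smooth profiles. The function $\zeta$ is supported in $(-r_0,r_0)$, where $0\le\zeta(s)\le1-s^2$, and $\zeta(0)=1$. The function $\theta$ is odd and nondecreasing, equal to $s$ on $[0,r_0]$ and to a constant not larger than $2r_0$ on $[2r_0,\infty)$. The function $\zeta_1$ is supported in $(-3r_0,3r_0)$ and equals one on $[-2r_0,2r_0]$. With $D_t=\partial_t+B\cdot\nabla$, we have $D_ts=0$ on $\{|s|\le2r_0\}$. This identity and its gradient give
\begin{equation}\label{eq:transport}
D_t\vartheta=0,\qquad\xi\cdot D_t\xi=0,\qquad q\cdot D_t\xi=-\xi\cdot(q\cdot\nabla)B\quad(q\in\R^d).
\end{equation}
The function $g=\dv\xi-\bu$ vanishes on $\bG$ and is smooth on each side. Since $B$ transports $\bG$, the same is true of $D_tg$. Hence we can fix $K\ge2\sup|B|$ such that
\begin{equation}\label{eq:g}
|g|+|D_tg|\le(K-1)|\vartheta| .
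\end{equation}

The relative entropy is
\[
\En(t)=\Big(e(t)-\int\chi\dv\xi\Big)+\int(\chi-\bc)\vartheta .
\]
The bracket is at least $\int(1-p\cdot\xi)\dd\mu_t\ge0$, by \ref{W1} and \ref{W4}, and $(\chi-\bc)\vartheta=|\chi-\bc||\vartheta|$. We also use
\[
z=v-\bu,\qquad W=\nabla(u-\bu)+(\chi-\bc)B,\qquad Z=\nabla z+(\chi-\bc)B,\qquad G=K\nabla\vartheta-(\chi-\bc)B .
\]
The term $(\chi-\bc)B$ in $W$ and $Z$ accounts for the fact that the gradients of the two potentials jump on different interfaces. Finally, let $A(y)=\int_{-3r_0}^{3r_0}|\chi-\bc|(y,s)\dd s$.

\begin{lemma}[Coercivity]\label{lem:coerc}
At every time,
\begin{equation}\label{eq:coerc}
\int\big(|p-\xi|^2+\vartheta^2\big)\dd\mu_t+\int_{\bG}A^2\dd S+|E\triangle\bE|^2\le C\En .
\end{equation}
At a time at which \ref{W3} holds and $\En\le\delta_0$,
\begin{equation}\label{eq:z}
\|z\|\le C\big(\|Z\|+\En^{1/2}+\eps_1\big),\qquad\int_{\{|s|<3r_0\}}|\chi-\bc||z|\le C\En^{1/2}\big(\|Z\|+\En^{1/2}+\eps_1\big).
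\end{equation}
\end{lemma}

To treat the residuals, we fix a number $\alpha$, a time scale $\sigma$ and a length scale $\rho$ with
\begin{equation}\label{eq:scales}
0<\alpha\le\delta_0,\qquad\eps\le\alpha^{11d},\qquad\sigma=\alpha^6,\qquad\rho=\alpha^7 .
\end{equation}
By \eqref{eq:modulus} with $\ell=\alpha^2$,
\begin{equation}\label{eq:osc}
\|\chi(t)-\chi(t')\|_{L^1}+\|\bc(t)-\bc(t')\|_{L^1}\le C\alpha^2\qquad\text{if }|t-t'|\le\sigma .
\end{equation}

\begin{lemma}[The relative entropy inequality]\label{lem:entropy}
If $\En\le\delta_0$ on $[0,t)$, then
\[
\En(t)+\int_0^t\Big(\frac12\|W\|^2+\frac14\|Z\|^2\Big)\le C\Big(\En(0)+\alpha+\int_0^t\En\Big)-\int_0^t\!\!\int W\cdot G .
\]
\end{lemma}

The field $G$ has size one, so the last term cannot be absorbed by Young's inequality. The next lemma is the main step. It replaces $G$ by the gradient of a function whose sign separates the two phases of the $\eps$-solution.

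\begin{lemma}[A test function with the sign of the phases]\label{lem:test}
At a time at which \ref{W3} holds and $\En\le\delta_0$, there is $\psi\in H^1(\T)$ with $|\psi|\le C$ and
\begin{gather}
\|\nabla\psi-G\|^2\le\tfrac1{40}\|Z\|^2+C\big(\En+\rho+\eps_1^2\rho^{-2d}\big),\label{eq:psi1}\\
|\{\psi>0\}\cap E|+|\{\psi<0\}\setminus E|\le C\rho,\qquad\int|\chi-\bc||\psi|\le C\En .\label{eq:psi2}
\end{gather}
\end{lemma}

Testing the continuity equation with $\psi$ over the preceding time interval of length $\sigma$ gives the following bound.

\begin{lemma}[The flux term]\label{lem:flux}
If $\En\le\delta_0$ on $[0,t)$, then
\[
-\int_0^t\!\!\int W\cdot G\le\frac18\int_0^t\big(\|W\|^2+\|Z\|^2\big)+C\Big(\alpha+\int_0^t\En\Big).
\]
\end{lemma}

The four lemmas are proved in Sections~\ref{app:entropy}--\ref{app:flux}.

\begin{proof}[Proof of Theorem~\ref{thm:stab}]
Since $\int\bc\dv\xi=P(\bE)$, we have $\En(0)\le C\mathfrak d$. We take $\alpha=\mathfrak d$ if $\mathfrak d>0$, and an arbitrarily small $\alpha>0$ otherwise. Let $t_*$ be the supremum of the $t\le T$ such that $\En\le\delta_0$ on $[0,t]$. Lemmas~\ref{lem:entropy} and~\ref{lem:flux} and Gronwall's inequality give
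\begin{equation}\label{eq:final}
\En(t)+\int_0^t\big(\|W\|^2+\|Z\|^2\big)\le C\alpha\qquad(0\le t\le t_*).
\end{equation}
Since $e$ is nonincreasing, \eqref{eq:osc} gives $\En(t)\le\En(t_*)+C\alpha^2$ for $t_*\le t\le\min(t_*+\sigma,T)$. Hence $t_*=T$ if $\mathfrak d$ is small. If $\mathfrak d=0$, we let $\alpha\to0$. Thus \eqref{eq:final} holds on $[0,T]$ with $C\mathfrak d$ on the right.

The volume and the distance in the theorem are bounded by \eqref{eq:coerc}. For the perimeter, we use $\int\chi\dv\xi\le P(E)\le\En+\int\chi\dv\xi$ and $|\int\chi\dv\xi-P(\bE)|\le C|E\triangle\bE|$. For the potential, we use $\|\nabla(u-\bu)\|^2\le2\|W\|^2+C|E\triangle\bE|$.
\end{proof}

\section{The fully discrete scheme and the proof of the main theorem}\label{sec:fd}

In this section, $d\in\{2,3\}$. Constants depend only on $T$, on an upper bound for $P(E^0)$, and on a positive lower bound for $|E^0|(1-|E^0|)$.

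For a Lipschitz field $U$ on $\Gamma$, let $N_U$ be the oriented area element of the map $x\mapsto x+U(x)$. If $d=3$ and $\mathbf t_1,\mathbf t_2$ are orthonormal tangent vectors with $\mathbf t_1\times\mathbf t_2=n$, then $N_U=(\mathbf t_1+\partial_{\mathbf t_1}U)\times(\mathbf t_2+\partial_{\mathbf t_2}U)$. If $d=2$, then $N_U$ is the image of $\mathbf t_1+\partial_{\mathbf t_1}U$ under the rotation that takes $\mathbf t_1$ to $n$. The inequality between the geometric and the arithmetic mean gives, as in \cite{BGN08},
\begin{equation}\label{eq:area}
|N_U|\le1+\dv_\Gamma U+\tfrac12|\nabla_\Gamma U|^2,\qquad\text{and}\qquad|N_U-n|\le C\big(|\nabla_\Gamma U|+|\nabla_\Gamma U|^2\big).
\end{equation}

\begin{lemma}[Solvability and energy]\label{lem:energy}
The system \eqref{eq:step1}--\eqref{eq:step2} is uniquely solvable, and
\begin{gather}
P(E^{m+1})\le P(\tilde E^{m+1})\le|Dw|(\T)\le P(E^m)-\tau\big(\|\nabla u^m\|^2+\beta\|V^m\|_{H^1(\Gamma^m)}^2\big),\label{eq:energy}\\
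\beta\|V^m\|_{H^1(\Gamma^m)}+\beta\|\nabla u^m\|^2\le C.\label{eq:apriori}
\end{gather}
\end{lemma}

\begin{proof}
We insert \eqref{eq:green} into \eqref{eq:step2} and use $\nabla_\Gamma\mathrm{id}:\nabla_\Gamma\varphi=\dv_\Gamma\varphi$. The matrix $\mathcal G_L(X_i-X_j)$ is positive semidefinite. Hence the system is the optimality condition for a strictly convex quadratic functional on the subspace $\sum_j\omega_j\cdot V(X_j)=0$, with the multiplier $\langle u\rangle$. This determines $V$, and it determines $\langle u\rangle$ unless all $\omega_j$ vanish. The tests $\varphi=V$ and $\psi=u$ give
\begin{equation}\label{eq:tested}
\int_\Gamma\dv_\Gamma V\dd S+\tau\|\nabla_\Gamma V\|_{L^2(\Gamma)}^2+\beta\|V\|_{H^1(\Gamma)}^2+\|\nabla u\|^2=0 .
\end{equation}
By \ref{A:homotopy}, we have $|Dw|(\T)\le\int_\Gamma|N_{\tau V}|\dd S$, and \eqref{eq:area} and \eqref{eq:tested} give the last inequality in \eqref{eq:energy}. The other two are \eqref{eq:remesh} and the coarea formula. The first term of \eqref{eq:tested} is at most $CP(E^m)^{1/2}\|V\|_{H^1(\Gamma)}$ in absolute value, which gives \eqref{eq:apriori}.
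\end{proof}

The next lemma compares the change of the set, including any change of its topology, with the normal displacement. It needs no pointwise bound for the displacement.

\begin{lemma}[One-step consistency]\label{lem:clip}
Let $U=\tau V^m$ and $a_m=\|U\|_{H^1(\Gamma^m)}$. If $\tau/\beta$ is small enough, then, for all $\psi\in C^1(\T)$,
\[
\Big|\int_{\tilde E^{m+1}}\psi-\int_{E^m}\psi-\int_{\Gamma^m}\psi\,U\cdot n\dd S\Big|\le C\Big(a_m^2+(\tau/\beta)^{1/d}\big(P(E^m)-P(\tilde E^{m+1})\big)\Big)\|\psi\|_{C^1}.
\]
\end{lemma}

Both terms on the right are summable over the steps by \eqref{eq:energy}. This leads to the link with Section~\ref{sec:stab}.

\begin{lemma}[The iterates form an approximate solution]\label{lem:approx}
Let $T>0$, and let $\eps_*$ be small enough. Then $E_h$, its boundary varifolds and $u=v=u_h$ form a $C\eps_*$-solution on $[0,T]$ with initial energy $P(E^0)+C\tau/\beta$. Moreover, $\|u_h\|_{L^2(0,T;H^1)}\le C$.
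\end{lemma}

Lemmas~\ref{lem:clip} and~\ref{lem:approx} are proved in Section~\ref{app:scheme}.

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:proof}
Part (a) is contained in Lemma~\ref{lem:energy}. Part (c) follows from Lemma~\ref{lem:approx} and Theorem~\ref{thm:stab}, since $\mathfrak d\le C(\eps_0+\eps_*^{1/(11d)})$.

For (b), we fix $T$. A diagonal argument then covers $[0,\infty)$. The sets $E_h(t)$ have bounded perimeter, so their indicators lie in a compact subset of $L^1$. By \eqref{eq:modulus} and the Arzel\`a--Ascoli argument, a subsequence converges in $L^1$, uniformly in $t$, to a family $E(t)$ that is continuous in $L^1$ and satisfies $E(0)=E_0$. Along a further subsequence, $u_h\rightharpoonup u$ in $L^2(0,T;H^1)$, and the nonincreasing functions $P(E_h(t))$ converge pointwise to a function $\mathfrak e(t)$, by Helly's theorem. We may also assume that the boundary varifolds converge weakly on $[0,T]\times\T\times\mathbb S^{d-1}$. Their masses are bounded uniformly in $t$, so the limit has the form $\mathrm dt\otimes\mu_t$, with $\mu_t(\T)=\mathfrak e(t)$ for almost all $t$.

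Condition \ref{W2} passes to the limit for every $t$. We multiply \ref{W1} and \ref{W3} by a continuous function of $t$ and integrate. They pass to the limit because the indicators converge strongly in $L^2$ and the potentials converge weakly in $L^2(0,T;H^1)$. Using a countable dense set of fields $Y$, we obtain \ref{W1} and \ref{W3} with $\eps=0$ for almost all $t$. By \eqref{eq:energy} and \eqref{eq:apriori},
\[
P(E_h(t))+\int_{t'}^t\|\nabla u_h\|^2\le P(E_h(t'))+C\tau/\beta\qquad(t'\le t).
\]
Hence $\mathfrak e(t)+\int_{t'}^t\|\nabla u\|^2\le\mathfrak e(t')$, and $\mathfrak e(0)=P(E_0)$. On the exceptional null set of times, we let $\mu_t$ be the boundary varifold of $E(t)$. Since $P(E(t))\le\mathfrak e(t)$ by lower semicontinuity, \ref{W1} and \ref{W4} then hold for every $t$. This proves (b).

For (d), let $(E,\mu,u,u)$ be any limit in (b). Theorem~\ref{thm:stab} with $\mathfrak d=0$ gives $E=\bE$ and $\nabla u=\nabla\bu$ on $[0,T_1)$, and so $e(t)=P(\bE(t))$ there, by \eqref{eq:smooth}. By continuity, $E(T_1)=\bE(T_1)$ and $e(T_1)=P(\bE(T_1))$. The restriction to $[T_1,T]$ is a weak solution with initial energy $e(T_1)$, and we repeat the argument on each $[T_{i-1},T_i)$. Thus every limit equals $\bE$, and the whole family converges. \qed

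\appendix

\section{Conventions and external inputs}\label{app:tools}

We write $\phi_\rho$ for the convolution of $\phi$ with a fixed smooth, even, nonnegative mollifier supported in $B_\rho$. We use the basic theory of $BV$ functions \cite[Ch.~3]{AFP}, in particular the coarea formula and the relative isoperimetric and Sobolev--Poincar\'e inequalities. We also use the following facts.

\begin{enumerate}[label=(A\arabic*)]
\item\label{A:moll} If $|\phi|\le C$ and $|D\phi|(\T)\le C$, then
\[
\|\phi-\phi_\rho\|_{L^1}+\|\phi-\phi_\rho\|^2\le C\rho,\qquad\|\nabla\phi_\rho\|^2\le C\rho^{-1},\qquad\|\phi_\rho\|_{C^2}\le C\rho^{-2}.
\]
The first bound also holds for averages over balls of radius $\rho$, and the last needs only $|\phi|\le C$.

\item\label{A:slice} \emph{Slicing} \cite[Thm.~3.108 and \S2.11]{AFP}. Let $E$ have finite perimeter, and let $\mathcal N=\{|s|<r_0\}$. For almost every $y\in\bG$, the function $\chi(y,\cdot)$ has finitely many jumps in $(-r_0,r_0)$. They lie exactly at the points of $\partial^*E$, and a jump is downward if $n\cdot\nu>0$ and upward if $n\cdot\nu<0$. For a Borel set $S\subset\partial^*E\cap\mathcal N$, the integral $\int_S|n\cdot\nu|\dd S$ is comparable to the integral over $\bG$ of the number of jumps in $S$. The derivative of $\chi$ in the variable $y$ is bounded by $C|n-\nu|\dd S$ on $\partial^*E$.

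\item\label{A:lip} \emph{Maximal functions and Lipschitz truncation} \cite[Ch.~I]{Stein}, \cite[Thm.~5.34]{AFP}. On $\T$ and on $\bG$, the maximal operator $\mathcal M$ is of weak type $(1,1)$ for measures and is bounded on $L^2$. If $f_0\in BV(\bG)$ and $|f_0|\le r_0$, there is a $C$-Lipschitz function $f$ with $|f|\le r_0$ and $f=f_0$ almost everywhere on $\{\mathcal M|Df_0|\le1\}$. Almost everywhere on $\{f=f_0\}$, the gradient $\nabla f$ is the density of the absolutely continuous part of $Df_0$.

\item\label{A:bessel} \emph{Bessel potentials} \cite[Ch.~V, \S3]{Stein}. The operator $(1-\Delta)^{-1/2}$ is bounded from $L^2(\T)$ to $H^1(\T)$. It is the convolution with a positive kernel that is at least $c|x|^{1-d}$ for $|x|\le\frac14$.

\item\label{A:homotopy} \emph{The homotopy formula} \cite[4.1.9, 4.1.14 and 4.1.25]{Fed}. Let $E$ be polyhedral with boundary $\Gamma$, and let $U:\Gamma\to\R^d$ be Lipschitz. There is $w_U\in BV(\T;\Z)$ such that, for all $\psi\in C(\T)$ and $Y\in C^1(\T;\R^d)$,
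\begin{align*}
\int(w_U-\chi)\psi&=\int_0^1\!\!\int_\Gamma\psi(x+\lambda U)\,U\cdot N_{\lambda U}\dd S\dd\lambda,\\
\int w_U\dv Y&=\int_\Gamma Y(x+U)\cdot N_U\dd S .
\end{align*}
The function $w$ of the scheme is $w_U$ plus an integer.

\item\label{A:interp} \emph{Interpolation} \cite{KT15}. On a mesh of size $h$, we have $|\phi-I_h\phi|+h|\nabla_\Gamma(\phi-I_h\phi)|\le Ch^2\|\phi\|_{C^2}$. For the gradient on a triangle of diameter $l$, Rolle's theorem bounds the derivative of the error in each edge direction by $Cl\|\phi\|_{C^2}$. The two edges at the largest angle $\gamma$ then bound the gradient by $Cl\|\phi\|_{C^2}/\sin\gamma$, and $l/\sin\gamma$ is twice the circumradius.
\end{enumerate}

\section{The new arguments}\label{app:new}

\subsection{The relative entropy}\label{app:entropy}

\begin{proof}[Proof of Lemma~\ref{lem:coerc}]
Since $|\xi|\le1-\vartheta^2$, we have $\vartheta^2\le1-p\cdot\xi$ and $|p-\xi|^2\le2(1-p\cdot\xi)$. The integral of $|\theta|$ over a subset of $(-3r_0,3r_0)$ of measure $A$ is at least $A^2/12$, and $|\vartheta|\ge r_0$ outside $\{|s|<r_0\}$. These facts give \eqref{eq:coerc}.

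Let $\phi\in H^1(\T)$. We bound the supremum of $|\phi|$ on each normal segment by its $W^{1,1}$ norm there, and obtain
\begin{equation}\label{eq:trace}
\int_{\{|s|<3r_0\}}|\chi-\bc||\phi|\le C\int_{\bG}A(y)\int_{-3r_0}^{3r_0}\big(|\phi|+|\nabla\phi|\big)\dd s\dd S(y).
\end{equation}
In particular, $\|(\chi-\bc)B\|_{H^{-1}}\le C\En^{1/2}$, and therefore
\begin{equation}\label{eq:zosc}
\|z-\langle z\rangle\|\le C\|\nabla z\|_{H^{-1}}\le C\big(\|Z\|+\En^{1/2}\big).
\end{equation}

For the mean, we use \ref{W3} with $Y=\xi$, and \ref{W1} with $Y=\bu\xi$. The latter extends to Lipschitz fields by mollification. This gives
\[
\int\chi\dv(z\xi)=\int\big(g+\bu(1-p\cdot\xi)-p\cdot(p\cdot\nabla)\xi\big)\dd\mu_t+O(\eps_1)=O\big(\En^{1/2}+\eps_1\big),
\]
by \eqref{eq:g}, \eqref{eq:coerc} and $|\xi\cdot(\xi\cdot\nabla)\xi|=\zeta^2|\zeta'|\le C|\vartheta|$. The left side equals
\[
\langle z\rangle\int\chi\dv\xi+\int\chi(z-\langle z\rangle)\dv\xi+\int\chi\,\xi\cdot\big(Z-(\chi-\bc)B\big).
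\]
The last two terms are $O(\|Z\|+\En^{1/2})$, and $\int\chi\dv\xi\ge P(\bE)-C\En^{1/2}\ge c$. With \eqref{eq:zosc}, this proves the first bound of \eqref{eq:z}. The second follows from \eqref{eq:trace} with $\phi=z$, since $|\nabla z|\le|Z|+C|\chi-\bc|$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:entropy}]
Let $\Psi=K\vartheta-\bu$ and
\[
F=e-P(\bE)+\int(\chi-\bc)\Psi=\Big(e-\int\chi\dv\xi\Big)+\int(\chi-\bc)(g+K\vartheta).
\]
By \eqref{eq:g}, we have $\En\le F\le2K\En$.

We first justify the test function $\Psi$. Let $\mathcal R_t(\psi)$ be the expression inside the absolute value in \ref{W2}. By \eqref{eq:smooth} and an integration by parts in time, the spatial mollification $\Psi_\rho$ satisfies
\begin{multline*}
\Big[\int(\chi-\bc)\Psi_\rho\Big]_0^t-\int_0^t\!\!\int\big((\chi-\bc)\partial_t\Psi_\rho-\nabla(u-\bu)\cdot\nabla\Psi_\rho\big)\\
=\mathcal R_t(\Psi_\rho(t))-\int_0^t\mathcal R_{t'}(\partial_t\Psi_\rho(t'))\dd t'=O(\eps\rho^{-2}).
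\end{multline*}
The functions $\Psi$, $\nabla\Psi$ and $\partial_t\Psi$ are bounded in $L^\infty\cap BV$. By \ref{A:moll}, replacing $\Psi_\rho$ by $\Psi$ costs $O(\rho^{1/2})$. Both errors are $O(\alpha)$.

We add the evolution of $e-P(\bE)$, expand the squares around $\nabla\bu$, and use $\partial_t\vartheta=-B\cdot\nabla\vartheta$. This gives $F(t)-F(0)=\int_0^tQ+O(\alpha)$ with
\[
Q=-\frac12\|\nabla(u-\bu)\|^2-\frac12\|\nabla z\|^2-\int\nabla z\cdot\nabla\bu-K\int W\cdot\nabla\vartheta-\int(\chi-\bc)\partial_t\bu .
\]
By \eqref{eq:smooth} and \ref{W3} with $Y=B$,
\[
-\int\nabla z\cdot\nabla\bu=\int\bc\dv(zB)=\int\dv_pB\dd\mu_t-\int\chi\dv(\bu B)-\int(\chi-\bc)\dv(zB)+O(\eps_1).
\]
With $b=(\chi-\bc)B$, we have the pointwise identity
\[
-\tfrac12|W-b|^2-\tfrac12|Z-b|^2-b\cdot(Z-b)=-\tfrac12|W|^2-\tfrac12|Z|^2+b\cdot W .
\]
Therefore
\begin{equation}\label{eq:Q}
Q=-\frac12\|W\|^2-\frac12\|Z\|^2-\int W\cdot G-\int(\chi-\bc)z\dv B+R+O(\eps_1),
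\end{equation}
where
\[
R=\int\dv_pB\dd\mu_t-\int\chi\dv(\bu B)-\int(\chi-\bc)\partial_t\bu .
\]

We claim that $|R|\le C\En$. We insert $\bu=\dv\xi-g$. Since $\nu\cdot\partial_t\xi=0$ and $g=0$ on $\bG$, we have $\int\bc\dv\partial_t\xi=\int\bc\dv(gB)=0$. Hence, by \ref{W1},
\[
R=\int\big(\dv_pB-p\cdot\partial_t\xi-(p\cdot B)\dv\xi\big)\dd\mu_t+\int(\chi-\bc)\big(D_tg+g\dv B\big).
\]
The second integral is $O(\En)$ by \eqref{eq:g}. For the first, we follow \cite{FLS20}. The fields $B$ and $\xi$ are parallel, so $B\otimes\xi=\xi\otimes B$, and the divergence of this identity is
\[
B\dv\xi=(B\cdot\nabla)\xi+\xi\dv B-(\xi\cdot\nabla)B .
\]
With $q=p-\xi$ and \eqref{eq:transport}, the first integrand becomes
\[
(1-p\cdot\xi)\dv B-p\cdot(q\cdot\nabla)B-p\cdot D_t\xi=(1-p\cdot\xi)\dv B-q\cdot(q\cdot\nabla)B ,
\]
and \eqref{eq:coerc} proves the claim.

Finally, \eqref{eq:z} bounds the term with $z\dv B$ in \eqref{eq:Q} by $\frac14\|Z\|^2+C(\En+\eps_1)$. Since $\int_0^T\eps_1\le C\alpha$, the lemma follows.
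\end{proof}

\subsection{The test function}\label{app:test}

\begin{proof}[Proof of Lemma~\ref{lem:test}]
The time is fixed, and we write $\mu=\mu_t$. Let $c_0\in(0,1)$ be a small constant, chosen in Step~4. If $\eps_1>c_0\rho^d$, we take $\psi=0$, which is admissible because $G$ is bounded. We assume from now on that $\eps_1\le c_0\rho^d$.

\emph{Step 1: a Lipschitz graph.} We show that there is a $C$-Lipschitz function $f$ on $\bG$ with the following property. Let $\Sigma=\{s=f(y)\}$, and let $E_f$ be the set that equals $\{s<f(y)\}$ in $\mathcal N=\{|s|<r_0\}$ and equals $\bE$ elsewhere. Then
\begin{equation}\label{eq:graph}
\|f\|_{H^1(\bG)}^2+\mu(\T\setminus\Sigma)+|E\triangle E_f|\le C\En,\qquad|f|\le r_0/8 .
\end{equation}

Since $P(E)\le e$, we have $\int_{\partial^*E}(1-n\cdot\xi)\dd S\le\En$. In $\mathcal N$, we have $|n-\nu|^2\le4(1-n\cdot\xi)$, and so
\begin{equation}\label{eq:tilt}
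\int_{\partial^*E\cap\mathcal N}|n-\nu|^2\dd S\le4\En .
\end{equation}
Moreover, \ref{W1} identifies the vector measures $\int p\dd\mu(\cdot,p)$ and $n\dd S|_{\partial^*E}$. Hence, for every Borel set $S\subset\T$,
\begin{equation}\label{eq:muS}
\mu(S)\le\En+\int_{S\cap\partial^*E\cap\mathcal N}|n\cdot\nu|\dd S .
\end{equation}

Let $j(y)$ be the number of jumps of $\chi(y,\cdot)$ in $(-r_0,r_0)$, and let $j_+(y)$ be the number of upward jumps. Then $j\le2j_++1$, and $\int_{\bG}j_+\le C\En$ by \ref{A:slice} and \eqref{eq:tilt}. We call $y$ regular if $j(y)=1$ and $j_+(y)=0$. At any other point, either $j_+\ge1$, or $j=0$ and then $A\ge r_0$. By \eqref{eq:coerc}, the irregular points have measure at most $C\En$. We also note that
\begin{equation}\label{eq:jumps}
\int_{\mathcal Y}j\dd S\le C\En+|\mathcal Y|\qquad\text{for every Borel set }\mathcal Y\subset\bG .
\end{equation}

Let $f_0(y)=\int_{-r_0}^{r_0}(\chi-\bc)(y,s)\dd s$. Then $|f_0|\le\min(A,r_0)$, and at a regular point the jump lies at $s=f_0(y)$. By \ref{A:slice}, $|Df_0|$ is bounded by the push-forward under $\pi$ of the measure $C|n-\nu|\dd S$ on $\partial^*E\cap\mathcal N$. Let $S_1$ be the part of this set that lies over regular points and has $n\cdot\nu\ge\frac12$. The rest has area at most $C\En$, by \eqref{eq:tilt} and \eqref{eq:jumps}. On $S_1$, the map $\pi$ is injective with Jacobian bounded above and below. Hence
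\[
|Df_0|\le g_0\dd S+\lambda_0,\qquad\|g_0\|_{L^2(\bG)}^2+\lambda_0(\bG)\le C\En ,
\]
with a function $g_0\ge0$ and a measure $\lambda_0\ge0$.

Let $f$ be the function given by \ref{A:lip}. The maximal inequalities show that $|\{f\ne f_0\}|\le C\En$. On $\{f=f_0\}$, we have $|\nabla f|\le\min(C,g_0+\lambda_0')$, where $\lambda_0'$ is the density of the absolutely continuous part of $\lambda_0$. Thus $|\nabla f|^2\le C(g_0^2+\lambda_0')$ there, and $\|f\|_{H^1}^2\le C\En$ follows. The Lipschitz bound gives $|f|\le C\En^{1/(d+1)}\le r_0/8$ for small $\delta_0$.

Let $\mathcal Y$ be the set of points that are irregular or have $f\ne f_0$, so that $|\mathcal Y|\le C\En$. Over its complement, the slices of $E$ and $E_f$ in $\mathcal N$ agree, and the only jump lies on $\Sigma$. Now \eqref{eq:muS}, \ref{A:slice} and \eqref{eq:jumps} give $\mu(\T\setminus\Sigma)\le C\En$. Also, $|E\triangle E_f|\le C|\mathcal Y|+\En/r_0$. This proves \eqref{eq:graph}.

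\emph{Step 2: a potential for $G$.} Let $0\le\zeta_0\le1$ be smooth, supported in $(-r_0,r_0)$ and equal to one on $[-r_0/2,r_0/2]$. With $a^\pm=\max(\pm a,0)$, we define
\[
\Theta=K\vartheta+\zeta_0(s)\big(\bV\Phi-Kf\big),\qquad\Phi=(f^+-s^+)^++(f^--s^-)^+ .
\]
We have $0\le\Phi\le\min(|f|,|s-f|)$ and $\partial_s\Phi=-(\chi_{E_f}-\bc)$. For $|s|\le r_0/2$, the function $\Theta$ equals $K(s-f)+\bV\Phi$, and $|\bV|\le K/2$. For $|s|\ge r_0/2$, we have $|K\vartheta|\ge Kr_0/2$ and $|\Theta-K\vartheta|\le3Kr_0/16$. Hence $\Theta$ is negative in $E_f$, zero on $\Sigma$ and positive elsewhere, and
\begin{equation}\label{eq:Theta1}
|\{|\Theta|\le a\}|\le Ca\quad(a>0),\qquad|\Theta|\le K|\vartheta|+C|f|\one_{\mathcal N}.
\end{equation}
Moreover, $\Theta$ is Lipschitz with a constant $C_1\le C$, and
\[
\big|\nabla\Theta-K\nabla\vartheta+(\chi_{E_f}-\bc)B\big|\le C\big(|f|+|\nabla f|\big)\one_{\mathcal N}.
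\]
By \eqref{eq:graph},
\begin{equation}\label{eq:Theta2}
\|\nabla\Theta-G\|^2\le C\En .
\end{equation}

\emph{Step 3: the truncation.} The function $\Theta$ has the right sign for $E_f$, and we now correct it for $E$. Let
\[
\lambda=\mu|_{\T\setminus\Sigma}+\one_{E\triangle E_f}\dd x,\qquad O=\big\{x:\lambda(B_a(x))>c_1a^d\text{ for some }a\in(0,\tfrac12)\big\},
\]
where $c_1=4^{-d}|B_1|/8$. The set $O$ is open, and $|O|\le C\En$ by \eqref{eq:graph} and \ref{A:lip}. For a constant $\Lambda\ge1$, we set
\begin{gather*}
r=\dist(\cdot,\T\setminus O)+2\rho,\qquad J=\|Z\|+(1-\Delta)^{-1/2}|Z|,\\
H=C_1r+\|\Theta\|_{L^\infty}(J/\Lambda-1)^+,\qquad\psi=(\Theta-H)^+-(-\Theta-H)^+ .
\end{gather*}
Here $r\le C(\En^{1/d}+\rho)$, and $\|J\|_{H^1}\le C\|Z\|$ by \ref{A:bessel}. We have
\[
|\nabla\psi-\nabla\Theta|\le C\one_{\{|\Theta|\le H\}}+|\nabla H|,\qquad|\nabla H|\le C\one_O+C|\nabla J|/\Lambda ,
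\]
and $\{|\Theta|\le H\}\subset O\cup\{J>\Lambda\}\cup\{|\Theta|\le2C_1\rho\}$. By \eqref{eq:Theta1}, \eqref{eq:Theta2} and Chebyshev's inequality,
\[
\|\nabla\psi-G\|^2\le C\big(\En+\rho+\Lambda^{-2}\|Z\|^2\big),
\]
with $C$ independent of $\Lambda$. We fix $\Lambda$ so large that \eqref{eq:psi1} holds. Since $|\psi|\le|\Theta|$, the function $\psi$ is bounded, and
\[
\int|\chi-\bc||\psi|\le K\En+C\int_{\bG}A|f|\dd S\le C\En .
\]

\emph{Step 4: the sign.} We claim that
\begin{equation}\label{eq:claim}
\psi(x)>0\quad\Longrightarrow\quad|E\cap B_\rho(x)|\le\tfrac14|B_\rho| .
\end{equation}
Let $\psi(x)>0$, let $r=r(x)$, and write $B_a$ for $B_a(x)$. Then $\Theta(x)>C_1r$ and $J(x)\le2\Lambda$. The first inequality gives $B_r\subset\{\Theta>0\}$, where $\lambda=\mu+\chi\dd x$. There is a point outside $O$ within the distance $r$ from $x$, and therefore
\begin{equation}\label{eq:start}
\mu(B_r)+|E\cap B_r|\le c_1(2r)^d=\tfrac18|B_{r/2}| .
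\end{equation}
The second inequality, together with \eqref{eq:z}, \ref{A:bessel} and $|\nabla v|\le|Z|+C$, gives
\[
\|v\|_{L^1}+\int_{B_{1/4}}\frac{|\nabla v(x')|}{|x-x'|^{d-1}}\dd x'\le C\Lambda .
\]
The derivative in $a$ of the mean of $|v|$ over $B_a$ is bounded by the mean of $|\nabla v|$. Integrating from $a$ to $\frac14$, we conclude that
\begin{equation}\label{eq:morrey}
a^{-d}\int_{B_a}\big(|v|+a|\nabla v|\big)\le C\Lambda\qquad(0<a\le\tfrac14).
\end{equation}

Let $k$ be smooth and nonincreasing, equal to one on $[0,\frac12]$ and to zero on $[1,\infty)$. We set
\[
M(a)=a^{1-d}\int k\Big(\frac{|x'-x|}a\Big)\dd\mu(x'),\qquad Y(x')=k\Big(\frac{|x'-x|}a\Big)(x'-x).
\]
Since $k'\le0$, we have $\dv_pY\ge(d-1)k+a^{-1}|x'-x|k'$, and $\|Y\|_{C^2}\le C/a$. By \ref{W3} and \eqref{eq:morrey},
\[
-M'(a)\le a^{-d}\int\dv_pY\dd\mu\le C\Lambda+C\eps_1a^{-d-1}.
\]
We integrate from $2a$ to $r$ and use $M(r)\le Cr$, which follows from \eqref{eq:start}. This gives
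\[
a^{1-d}\mu(B_a)\le C\big(\Lambda r+c_0\big)\qquad(\rho\le a\le r/2).
\]
The perimeter of $E$ in $B_a$ is at most $\mu(B_a)$. We choose $c_0$ and $\delta_0$ so small that the last bound and the relative isoperimetric inequality exclude $|E\cap B_a|=\frac14|B_a|$ for all these $a$. The volume fraction is continuous in $a$, and it is at most $\frac18$ for $a=r/2$ by \eqref{eq:start}. Hence it stays below $\frac14$, which proves \eqref{eq:claim}.

On $\{\psi>0\}\cap E$, the function $\chi$ therefore differs from its average over balls of radius $\rho$ by at least $\frac34$. By \ref{A:moll}, this set has measure at most $C\rho$. The same argument, with $\T\setminus E$ in place of $E$, applies to $\{\psi<0\}\setminus E$. This completes the proof of \eqref{eq:psi2}.
\end{proof}

\subsection{The flux term}\label{app:flux}

\begin{proof}[Proof of Lemma~\ref{lem:flux}]
Let $W^\sigma(t_1)=\sigma^{-1}\int_{t_1-\sigma}^{t_1}W$. We fix $t_1\in[\sigma,t)$ at which \ref{W3} holds, and we let $\psi$ be the function of Lemma~\ref{lem:test} at that time. Quantities without a time argument are evaluated at $t_1$. Let $\mathsf r=\|\nabla\psi-G\|$, so that $\|\psi\|_{H^1}\le C+\mathsf r$. The field $G$ is bounded in $L^\infty\cap BV$, and \ref{A:moll} gives
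\begin{equation}\label{eq:flux1}
-\int W^\sigma\cdot G\le-\int W^\sigma\cdot\nabla\psi_\rho+\|W^\sigma\|\big(\mathsf r+C\rho^{1/2}\big).
\end{equation}
At each time $t'$, \eqref{eq:smooth} gives $\int\nabla\bu\cdot\nabla\psi_\rho=-\int\bc\dv(\psi_\rho B)$, and hence
\begin{equation}\label{eq:flux2}
-\int W(t')\cdot\nabla\psi_\rho=-\int\nabla u(t')\cdot\nabla\psi_\rho-\int\big((\chi B)(t')\cdot\nabla\psi_\rho+(\bc\dv B)(t')\,\psi_\rho\big).
\end{equation}
We average this identity over $t'\in(t_1-\sigma,t_1)$.

By \ref{W2} and \ref{A:moll}, the average of the first term on the right is at most
\[
\frac1\sigma\int\big(\chi(t_1)-\chi(t_1-\sigma)\big)\psi+\frac C\sigma\big(\rho+\eps\rho^{-2}\big).
\]
The integrand is nonpositive where $\psi>0$ and $\chi(t_1)=0$, and also where $\psi<0$ and $\chi(t_1)=1$. By \eqref{eq:psi2}, the integral is at most $C\rho$. By \eqref{eq:scales}, the whole expression is therefore at most $C\alpha$.

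In the second term of \eqref{eq:flux2}, we move the mollifier onto the coefficients, remove it, and replace $t'$ by $t_1$. By \ref{A:moll} and \eqref{eq:osc}, this costs $C\alpha\|\psi\|_{H^1}$. What remains is
\[
-\int\big(\chi B\cdot\nabla\psi+\bc\,\psi\dv B\big)=-\int\chi\dv(\psi B)+\int(\chi-\bc)\psi\dv B .
\]
The last integral is $O(\En)$ by \eqref{eq:psi2}. Moreover,
\[
\int\chi\dv(\psi B)=\int\chi\dv(\psi^+B)+\int(1-\chi)\dv(\psi^-B).
\]
These two integrands vanish almost everywhere outside the two sets in \eqref{eq:psi2}, so the sum is $O(\rho^{1/2}\|\psi\|_{H^1})$.

We insert these bounds into \eqref{eq:flux1} and use Young's inequality and \eqref{eq:psi1}. This gives
\begin{align*}
-\int W^\sigma\cdot G&\le\tfrac18\|W^\sigma\|^2+5\mathsf r^2+C(\En+\alpha)\\
&\le\tfrac18\big(\|W^\sigma\|^2+\|Z\|^2\big)+C\big(\En+\alpha+\eps_1^2\rho^{-2d}\big).
\end{align*}
The function $\psi$ no longer appears, and we integrate over $t_1\in(\sigma,t)$, an interval that may be empty. We have $\int_\sigma^t\|W^\sigma\|^2\le\int_0^t\|W\|^2$ and $\eps^2\rho^{-2d}\le\alpha$.

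It remains to remove the average. By Fubini's theorem,
\[
\int_0^t\!\!\int W\cdot G-\int_\sigma^t\!\!\int W^\sigma\cdot G=\int_0^t\!\!\int W(t')\cdot\Big(G(t')-\frac1\sigma\int_{(t',t'+\sigma)\cap(\sigma,t)}G\Big)\dd x\dd t' .
\]
The $L^2$ norm of the last bracket is at most $C\alpha$ for $\sigma\le t'\le t-\sigma$, by \eqref{eq:osc}, and at most $C$ otherwise. By \ref{W4}, we have $\int_0^T\|W\|^2\le C$. Hence the difference is $O(\alpha+\sigma^{1/2})=O(\alpha)$.
\end{proof}

\subsection{Consistency of the scheme}\label{app:scheme}

\begin{proof}[Proof of Lemma~\ref{lem:clip}]
We write $\chi$ and $\tilde\chi$ for the indicators of $E^m$ and $\tilde E^{m+1}$, and $a=a_m$. By \eqref{eq:apriori}, we have $a\le C\tau/\beta$, which is small.

Let $U'=U/\max(1,|U|)$, and let $w'=w_{U'}$ be the function of \ref{A:homotopy}. We have $|U'|\le\min(1,|U|)$, $|U-U'|\le|U|^2$ and $|\nabla_\Gamma U'|\le|\nabla_\Gamma U|$. The first formula of \ref{A:homotopy} and \eqref{eq:area} give
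\begin{equation}\label{eq:wprime}
\|w'-\chi\|_{L^1}\le Ca,\qquad\Big|\int(w'-\chi)\psi-\int_\Gamma\psi\,U\cdot n\dd S\Big|\le Ca^2\|\psi\|_{C^1}.
\end{equation}
The two moved surfaces differ only over $\{|U|>1\}$, a set of area at most $a^2$. By the second formula of \ref{A:homotopy},
\[
|D(w-w')|(\T)\le\int_{\{|U|>1\}}\big(|N_U|+|N_{U'}|\big)\dd S\le Ca^2 .
\]
The function $w-w'$ has an integer median $k$, and $\|w-w'-k\|_{L^1}\le Ca^2$ by the Poincar\'e inequality. The normalization of $w$ and \eqref{eq:wprime} give $|k|\le\frac12+Ca<1$, so $k=0$. Hence \eqref{eq:wprime} also holds with $w$ in place of $w'$.

It remains to bound $\phi=w-\tilde\chi$. By the coarea formula and \eqref{eq:energy},
\[
|D\phi|(\T)=\sum_{i\in\Z\setminus\{1\}}P(\{w\ge i\})=|Dw|(\T)-P(\tilde E^{m+1})\le P(E^m)-P(\tilde E^{m+1}).
\]
Where $\phi\ne0$, we have $w\notin\{0,1\}$. Thus $|\{\phi\ne0\}|\le\|w-\chi\|_{L^1}\le Ca\le\frac12$. The H\"older and Sobolev--Poincar\'e inequalities give
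\[
\|\phi\|_{L^1}\le|\{\phi\ne0\}|^{1/d}\|\phi\|_{L^{d/(d-1)}}\le Ca^{1/d}\big(P(E^m)-P(\tilde E^{m+1})\big),
\]
and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:approx}]
Condition \ref{W1} is the divergence theorem. Condition \ref{W4} follows from \eqref{eq:energy} and from $\tau\|\nabla u^m\|^2\le C\tau/\beta$, which accounts for the current step. By \eqref{eq:energy}, with sums over $t_m\le T$, we also have
\begin{equation}\label{eq:sums}
\sum_m\tau\beta\|V^m\|_{H^1(\Gamma^m)}^2\le C,\qquad\sum_ma_m^2\le C\tau/\beta,\qquad\sum_m\tau\|V^m\|_{L^1(\Gamma^m)}\le C\beta^{-1/2}.
\end{equation}

For \ref{W2}, let $\psi\in C^2(\T)$, and let $\Pi\psi$ be its Fourier projection onto $\mathcal P_L$. Since $d\le3$, the Cauchy--Schwarz inequality for the Fourier series gives $\|\psi-\Pi\psi\|_{L^\infty}\le CL^{-1/2}\|\psi\|_{C^2}$. We test \eqref{eq:step1} with $\Pi\psi$, which leaves $\int\nabla u^m\cdot\nabla\psi$ unchanged, and obtain
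\[
\int\nabla u^m\cdot\nabla\psi+\int_{\Gamma^m}\psi\,V^m\cdot n\dd S=\sum_j\int_{\Gamma^m}\big(\psi-\Pi\psi(X_j)\big)\varphi_j\,V^m(X_j)\cdot n\dd S .
\]
On every simplex, the integral of $\sum_j\varphi_j|V^m(X_j)|$ is at most $C$ times that of $|V^m|$. This is an equivalence of norms on the reference simplex, so $C$ does not depend on the shape. The right side is therefore bounded by $C(h+L^{-1/2})\|V^m\|_{L^1(\Gamma^m)}\|\psi\|_{C^2}$.

We multiply by $\tau$, combine with Lemma~\ref{lem:clip} and \eqref{eq:remesh}, and sum over the steps. The decrements of the perimeter add up to at most $P(E^0)$. The incomplete last step contributes at most $C\tau\beta^{-1/2}\|\psi\|_{C^1}$, by \eqref{eq:apriori}. With \eqref{eq:sums}, we obtain \ref{W2} with the residual
\[
C\big((\tau/\beta)^{1/d}+\beta^{-1/2}(h+L^{-1/2})+\eta\big)\le C\eps_* .
\]
In particular, $\psi=1$ shows that $|E^m|(1-|E^m|)\ge c>0$ for $t_m\le T$, if $\eps_*$ is small.

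For \ref{W3}, let $Y\in C^2(\T;\R^d)$, and test \eqref{eq:step2} with $\varphi=I_hY$. Its right side is $\int_{\Gamma^m}I_h(u^mY)\cdot n\dd S$. Since $u^m\in\mathcal P_L$ and $d\le3$, we have $\|u^m\|_{C^2}\le CL^{5/2}\|u^m\|_{H^1}$. By \ref{A:interp} and $\tau\le\beta$,
\begin{equation}\label{eq:GT}
\Big|\int_{\Gamma^m}\dv_\Gamma Y\dd S-\int_{E^m}\dv(u^mY)\Big|\le C\Big(h+\beta\|V^m\|_{H^1(\Gamma^m)}+h^2L^{5/2}\|u^m\|_{H^1}\Big)\|Y\|_{C^2}.
\end{equation}

We bound the mean of $u^m$ as in \cite{Chen96}. Let $\chi$ be the indicator of $E^m$, and let $Y=\nabla\Delta^{-1}(\chi_\ell-|E^m|)$. By \ref{A:moll}, a fixed small $\ell$ gives
\[
\int\chi\dv Y\ge|E^m|(1-|E^m|)-C\ell\ge c/2,\qquad\|Y\|_{C^2}\le C .
\]
We insert this field into \eqref{eq:GT} and use the Poincar\'e inequality and \eqref{eq:apriori}. This gives
\[
|\langle u^m\rangle|\le C\big(1+\|\nabla u^m\|+h^2L^{5/2}|\langle u^m\rangle|\big),
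\]
and the last term is absorbed for small $\eps_*$. Hence $\|u_h\|_{L^2(0,T;H^1)}\le C$, by \eqref{eq:energy}. By \eqref{eq:sums}, the bracket in \eqref{eq:GT} has $L^2(0,T)$ norm at most $C(h+\beta^{1/2}+h^2L^{5/2})\le C\eps_*$. This is \ref{W3}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFP} L.~Ambrosio, N.~Fusco and D.~Pallara, \emph{Functions of Bounded Variation and Free Discontinuity Problems}, Oxford University Press, 2000.

\bibitem{BL25} G.~Bai and B.~Li, Convergence of a stabilized parametric finite element method of the Barrett--Garcke--N\"urnberg type for curve shortening flow, \emph{Math. Comp.} 94 (2025).

\bibitem{BGN08} J.~W. Barrett, H.~Garcke and R.~N\"urnberg, On the parametric finite element approximation of evolving hypersurfaces in $\R^3$, \emph{J. Comput. Phys.} 227 (2008).

\bibitem{BGN10} J.~W. Barrett, H.~Garcke and R.~N\"urnberg, On stable parametric finite element methods for the Stefan problem and the Mullins--Sekerka problem with applications to dendritic growth, \emph{J. Comput. Phys.} 229 (2010).

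\bibitem{Chen96} X.~Chen, Global asymptotic limit of solutions of the Cahn--Hilliard equation, \emph{J. Differential Geom.} 44 (1996).

\bibitem{DS14} C.~De~Lellis and E.~Spadaro, Regularity of area minimizing currents I: gradient $L^p$ estimates, \emph{Geom. Funct. Anal.} 24 (2014).

\bibitem{Eto26} T.~Eto, Convergence of a parametric symmetric Galerkin boundary element method for the Mullins--Sekerka flow, arXiv preprint, November 2026.

\bibitem{EI26} T.~Eto and N.~Isobe, Oriented point-cloud varifolds for estimating the perimeter and computing its Wasserstein gradient flow, arXiv:2610.05064.

\bibitem{Fed} H.~Federer, \emph{Geometric Measure Theory}, Springer, 1969.

\bibitem{FP05} X.~Feng and A.~Prohl, Numerical analysis of the Cahn--Hilliard equation and approximation for the Hele-Shaw problem, \emph{Interfaces Free Bound.} 7 (2005).

\bibitem{FH20} J.~Fischer and S.~Hensel, Weak--strong uniqueness for the Navier--Stokes equation for two fluids with surface tension, \emph{Arch. Ration. Mech. Anal.} 236 (2020).

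\bibitem{FHLS} J.~Fischer, S.~Hensel, T.~Laux and T.~M. Simon, A weak-strong uniqueness principle for the Mullins--Sekerka equation, arXiv:2404.02682.

\bibitem{FLS20} J.~Fischer, T.~Laux and T.~M. Simon, Convergence rates of the Allen--Cahn equation to mean curvature flow: a short proof based on relative entropies, \emph{SIAM J. Math. Anal.} 52 (2020).

\bibitem{HS24} S.~Hensel and K.~Stinson, Weak solutions of Mullins--Sekerka flow as a Hilbert space gradient flow, \emph{Arch. Ration. Mech. Anal.} 248 (2024), Paper No.~8.

\bibitem{HL22} J.~Hu and B.~Li, Evolving finite element methods with an artificial tangential velocity for mean curvature flow and Willmore flow, \emph{Numer. Math.} 152 (2022).

\bibitem{KT15} K.~Kobayashi and T.~Tsuchiya, On the circumradius condition for piecewise linear triangular elements, \emph{Jpn. J. Ind. Appl. Math.} 32 (2015).

\bibitem{Li26a} Y.~Li, Convergence of the original BGN method for mean curvature flow, arXiv:2609.25402.

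\bibitem{Li26b} Y.~Li, Convergence of isoparametric BGN methods for mean curvature flow of closed surfaces with high-order finite elements, arXiv:2610.08972.

\bibitem{LS95} S.~Luckhaus and T.~Sturzenhecker, Implicit time discretization for the mean curvature flow equation, \emph{Calc. Var. Partial Differential Equations} 3 (1995).

\bibitem{MS63} W.~W. Mullins and R.~F. Sekerka, Morphological stability of a particle growing by diffusion or heat flow, \emph{J. Appl. Phys.} 34 (1963).

\bibitem{Nur23} R.~N\"urnberg, A structure preserving front tracking finite element method for the Mullins--Sekerka problem, \emph{J. Numer. Math.} 31 (2023).

\bibitem{Pol26} M.~Poluektov, Transformation front kinetics in deformable ferromagnets, arXiv:2602.03745.

\bibitem{QLHMR26} A.~Quiriny, J.~Lambrechts, M.~Henry, N.~Mo\"es and J.-F. Remacle, $N$-phase flow simulations using X-Mesh and an explicit marker interface representation, arXiv:2611.13921.

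\bibitem{Ram26} R.~Ramani, A sharp-diffuse interface model for intermittent and isolated topological transitions, arXiv:2608.24030.

\bibitem{Rao26} Q.~Rao, Tangential stability and fully discrete convergence of the classical BGN scheme for curve shortening flow, arXiv:2609.21868.

\bibitem{Rog05} M.~R\"oger, Existence of weak solutions for the Mullins--Sekerka flow, \emph{SIAM J. Math. Anal.} 37 (2005).

\bibitem{Sch01} R.~Sch\"atzle, Hypersurfaces with mean curvature given by an ambient Sobolev function, \emph{J. Differential Geom.} 58 (2001).

\bibitem{Stein} E.~M. Stein, \emph{Singular Integrals and Differentiability Properties of Functions}, Princeton University Press, 1970.

\end{thebibliography}

\end{document}
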